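\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HF}{H\mathbb F_p}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\R}{\mathcal R}
\newcommand{\Oo}{\mathcal O}
\newcommand{\W}{\mathcal W}
\newcommand{\sm}{\wedge}
\newcommand{\ra}{\rightarrow}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\colim}{\operatorname{colim}}

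\begin{document}

\title[Chromatic Smith theory for homotopy actions]{Chromatic Smith theory and the Balmer spectrum for homotopy actions on finite spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite $p$--group. Chromatic Smith theory, and with it the classification of thick tensor ideals, is now understood for $G$--spectra built from finitely many orbits. We treat arbitrary homotopy coherent actions of $G$ on $p$--complete finite spectra. These form a much larger category, whose objects come with no fixed points.

We show that the iterated Tate constructions of such an action are finite, and that they detect nilpotence. We deduce that every such action generates the same thick tensor ideal as a finite $G$--complex. Thus the two categories have the same Balmer spectrum, and chromatic Smith and Floyd theorems hold for homotopy actions, with unchanged blue shift numbers.

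We also find the invertible objects: every stable spherical fibration over $BG$ comes from a stable vector bundle.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is a prime, $G$ is a finite $p$--group, and homology has coefficients in $\F_p$. Smith theory compares a finite $G$--complex $X$ with its fixed point set. Its two basic statements are due to P.~A.~Smith and E.~E.~Floyd:

{\em If $X$ is acyclic then so is $X^G$, and in general
\begin{equation} \dim H_*(X^G) \leq \dim H_*(X). \end{equation}}

There are versions of these for the Morava $K$--theories $K(n)$, in which some height is lost on passing to fixed points. Balmer and Sanders \cite{BS} showed that finding this loss amounts to finding the Balmer spectrum of $\C_G$, the category of compact $p$--local genuine $G$--spectra. The abelian case was settled in \cite{six}. Kuhn and Lloyd \cite{KL} proved that each chromatic Smith theorem implies a Floyd inequality, and settled the extraspecial $2$--groups. They suggested that the loss between $H$ and $G$ is always $r_+(G,H)$, the least length of a subnormal chain from $H$ to $G$ with cyclic quotients. Proofs of this have recently been given by OpenAI \cite{OAI} and by Burklund, Hausmann, Levy and Meier \cite{BHLM}.

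All of this work concerns objects built from finitely many orbits. The homotopy invariant notion of a symmetry of a finite spectrum is more general.

\begin{defn} Let $S$ be the $p$--complete sphere. A {\em finite spectrum} will mean a perfect $S$--module; equivalently, a $p$--complete bounded below spectrum with finite total homology. Let $\B_G$ be the category of local systems of finite spectra on $BG$. Its objects are {\em homotopy actions}.
\end{defn}

Completing, and forgetting the fixed points, gives a functor $b:\C_G \ra \B_G$. By the Segal conjecture \cite{Car}, it is $p$--completion on groups of morphisms. But it misses most objects.

\begin{ex} \label{exotic} Let $\chi$ be a nontrivial complex character of $C_p$. The spherical fibrations over $BC_p$ form a pro-$p$ group, so there is an invertible object $S^{\lambda(\chi-2)}$ in $\B_{C_p}$ for each $\lambda \in \Z_p$. If $\lambda \notin \Z$, its Tate construction is zero (see \S\ref{tate section}). It is therefore not a retract of any object coming from $\C_{C_p}$. Compare Krause \cite{Kr}.
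\end{ex}

For actions on spaces, Dwyer and Wilkerson \cite{DW} recover the cohomology of the fixed points from the Borel construction, using the unstable condition on Steenrod operations. For spectra there is no such condition, and we are left with the following.

\begin{problem} \label{problem} Is there a Smith theory for homotopy actions on finite spectra? What are the thick tensor ideals of $\B_G$, and what are its invertible objects?
\end{problem}

We solve this problem for every $G$. Precise statements are in the next section.

\section{Main Results}

Smash products of nonequivariant and Borel spectra are taken over $S$. We put $K(0)=H\Q_p$ and $K(\infty)=\HF$, and let $k_n(X)$ be the dimension of $K(n)_*(X)$. The type of a finite spectrum is the least $n$ with $k_n \neq 0$; the zero spectrum has type $\infty$.

\subsection{Fixed points for homotopy actions}

\begin{thm} \label{finite thm} If $X \in \B_{C_p}$, then $X^{tC_p}$ is finite, and the pairing
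$$X^{tC_p} \sm (DX)^{tC_p} \ra S^{tC_p} \simeq S$$
is perfect.
\end{thm}

This case may be known to experts, but we know of no published proof. It allows us to iterate.

\begin{defn} A {\em flag} $\phi$ for $H \leq G$ is a chain $\{e\}=H_0< \dots <H_s=H$ of normal subgroups of $H$, each of index $p$ in the next. For $X \in \B_G$, let $\Psi_\phi X$ be the finite spectrum
$$ \Psi_\phi X = (\cdots(X^{tH_1})^{tH_2/H_1}\cdots)^{tH_s/H_{s-1}}.$$
\end{defn}

For $Y \in \C_G$, $\Psi_\phi bY$ is the completion of the geometric fixed point spectrum $\Phi^HY$. Example \ref{exotic} shows that $\Psi_\phi$ can lose an invertible object, so we apply it to the ring $\End(X)=DX \sm X$.

\begin{thm} \label{flag thm} The type of $\Psi_\phi \End(X)$ depends only on $X$ and $H$, and not on the flag $\phi$.
\end{thm}

We denote this number by $\type_X(H)$. When $X=bY$, this is the usual type function of $Y$.

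\subsection{Nilpotence and thick ideals}

\begin{thm} \label{nil thm} A map $f:S \ra X$ in $\B_G$ is smash nilpotent if and only if $K(n)_*(\Psi_\phi f)=0$ for all $0\leq n \leq \infty$ and all flags $\phi$ for all subgroups of $G$.
\end{thm}

Let $\langle X \rangle$ be the thick tensor ideal generated by $X$. Our main theorem is the following.

\begin{thm} \label{main thm} Let $X,X' \in \B_G$.

{\bf (a)} $X' \in \langle X \rangle$ if and only if $\type_{X'}(H) \geq \type_X(H)$ for all $H \leq G$.

{\bf (b)} There is $Y \in \C_G$ with the same type function as $X$.

\noindent Thus $b$ induces a bijection between the thick tensor ideals of $\C_G$ and those of $\B_G$, and a homeomorphism of Balmer spectra.
\end{thm}

The proof does not use \cite{OAI} or \cite{BHLM}. Combined with \cite[Theorem 1.3]{BHLM}, it identifies the type functions of homotopy actions. They are exactly the conjugation invariant functions $f$ such that $f(H) \leq f(K)+1$ whenever $H \lhd K$ and $K/H$ is cyclic.

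\subsection{Application to Smith and Floyd theorems}

\begin{cor} \label{smith cor} Let $X \in \B_G$.

{\bf (a)} $\type_X(H) \leq \type_X(G)+r_+(G,H)$ for all $H \leq G$.

{\bf (b)} If $\phi$ is a flag for $G$ and $r=r_+(G,\{e\})$, then $k_n(\Psi_\phi X) \leq k_{n+r}(X)$ for all $n$.
\end{cor}

For example, if $G$ is cyclic of any order, then $k_n(\Psi_\phi X) \leq k_{n+1}(X)$ for every homotopy action $X$.

\subsection{Spherical fibrations over $BG$}

Let $BF$ classify stable spherical fibrations. The Segal conjecture computes $[BG,F]$. The next theorem computes the group one degree higher. Recall that $[BG,BO]=\Z_p \otimes \widetilde{RO}(G)$, by the Atiyah--Segal completion theorem.

\begin{thm} \label{pic thm} The map $J:[BG,BO] \ra [BG,BF]$ is onto. Its kernel consists of those $V$ with $\dim V^H=0$ for all $H \leq G$. Thus $[BG,BF]$ is a free $\Z_p$--module, whose rank is the number of conjugacy classes of nontrivial cyclic subgroups of $G$.
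\end{thm}

For actions on finite dimensional homology spheres, the linearity of dimension functions is due to Dotzel and Hamrick \cite{DH}. An unstable classification of homotopy actions on spheres has been announced by Grodal and Smith. Neither setting includes Example \ref{exotic}.

\subsection{Organization of the rest of the paper}

Section \ref{background} collects known results. In \S\ref{algebra section} we show that, once Euler classes are inverted, the Steenrod operations over an elementary abelian group separate into differential operators and a second copy of the Steenrod algebra. This is a form of the mechanism behind the Singer construction and the Ext calculations of \cite{Lin, AGM}, valid for all coefficients. We use it in \S\ref{tate section} to compute the homology of Tate constructions.

The key step is in \S\ref{continuation section}. There we show that a map defined over the sphere behaves, on the cohomology variety of $G$, like a flat section of a bundle. If it vanishes near one point, it vanishes along a whole stratum. This plays the role of Serre's theorem on ideals closed under Steenrod operations. Theorems \ref{flag thm} and \ref{nil thm} are deduced in \S\ref{nil section}, Theorem \ref{main thm} in \S\ref{thick section}, and Theorem \ref{pic thm} in \S\ref{pic section}.

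\section{Background} \label{background}

\subsection{Tate constructions}

For a Borel $G$--spectrum $W$, let $\beta W$ be the associated cofree genuine $G$--spectrum. For $E \lhd G$, let $W^{\tau E}$ be the Borel $G/E$--spectrum underlying $\Phi^E\beta W$. This functor is exact and lax symmetric monoidal. Nonequivariantly it is $\colim_k (S^{kV} \sm W)^{hE}$, where $V$ is the reduced complex regular representation of $E$. If $E$ has order $p$, it is $W^{tE}$.

We use the Segal conjecture \cite{Car} in the following form. For $Y \in \C_G$, the map $Y \ra \beta bY$ is a $p$--completion. In particular, $b$ is faithful. If $Z \lhd G$ has order $p$, then $(bY)^{tZ} \simeq b(\Phi^ZY)$.

\subsection{Truncated spheres}

Let $S_m=\tau_{\leq m}S$, an $E_\infty$--ring, and write $X_m=S_m \sm X$. If $f \in \pi_*X^{hG}$, let $f_m$ be its image in $\pi_*X_m^{hG}$.

Let $E$ be elementary abelian of rank $r$. Then
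$$H^*(BE)=\Lambda(x_1,\dots,x_r)\otimes \F_p[t_1,\dots,t_r].$$
The common degree of the $t_i$ is $|t|=2$. When $p=2$, we instead have $|t|=1$, and all exterior variables are to be omitted, here and below. Let $\Delta$ be the product of the nonzero linear forms in the $t_i$.

\begin{lem} \label{standard lem} Let $X \in \B_G$.

{\bf (a)} Each class in $H^*(BG)$ has a $p^e$th power that lifts to $\pi_*S_m^{hG}$. In nonzero degrees, $\pi_*S_m^{hG}$ is torsion, and the kernel of the map to $H^{-*}(BG)$ consists of nilpotent elements.

{\bf (b)} The ring $\pi_{2*}S_m^{hG}$ is noetherian, and $\pi_*X_m^{hG}$ is finitely generated over it.

{\bf (c)} For elementary abelian $E$, $\pi_*X_m^{\tau E}=\pi_*X_m^{hE}[\delta^{-1}]$, where $\delta$ is any lift of a positive power of $\Delta$.

{\bf (d)} $\pi_*X^{tG}=\lim_m \pi_*X_m^{tG}$.
\end{lem}

\begin{proof} The Bockstein spectral sequence of $BG$ and the homotopy fixed point spectral sequence of $S_m$ are multiplicative. Each has finitely many nonzero differentials, with targets of bounded exponent. So high $p$--power powers survive, and (a) follows. Then (b) follows from the finite generation of group cohomology \cite{Ev}. The same argument, applied to powers of a Thom class, shows that some multiple of $V$ is $S_m$--orientable. Its Euler class lifts a power of $\Delta$, up to sign, and this gives (c). Finally, the connectivity of $X \ra X_m$ tends to infinity, so both orbits and fixed points commute with the limit. The groups $\pi_iX_m^{tG}$ are finite, and (d) follows.
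\end{proof}

A {\em point} of $G$ is a ring homomorphism $\alpha: H^*(BG) \ra \overline{\F}_p$ other than the augmentation. Call a vector in $E \otimes \overline{\F}_p$ {\em generic} if $\Delta$ does not vanish on it. Quillen \cite{Qu} showed that the points correspond bijectively to conjugacy classes of pairs $(E,\alpha)$, with $E \leq G$ nontrivial elementary abelian and $\alpha$ generic for $E$.

We say that $f \in \pi_*X_m^{hG}$ {\em vanishes near $\alpha$} if $uf=0$ for some homogeneous $u \in \pi_*S_m^{hG}$ with $u(\alpha) \neq 0$. Suppose that $f$ vanishes near every point. Then, by (a) and the Nullstellensatz, each element of negative degree in $\pi_*S_m^{hG}$ has a power that kills $f$.

\subsection{Thick ideals} \label{xi subsection}

Let $\xi_X:I_X \ra S$ be the fiber of the unit of $\End(X)$. Exponents on maps, and on $I_X$, denote smash powers. The following facts hold in any rigid tensor triangulated category; see \cite{Bal}. For any map $\xi$, the objects $X'$ such that $\xi^k \sm X'=0$ for large $k$ form a thick tensor ideal. For $\xi=\xi_X$ this ideal is $\langle X \rangle$, and it contains $X'$ as soon as $\xi_X \sm X'$ is smash nilpotent.

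We also use the nonequivariant nilpotence theorem \cite[Theorem 3]{HS}: a map from the sphere to a $p$--local spectrum is smash nilpotent if it is zero in $K(n)_*$ for all $0 \leq n \leq \infty$.

\section{Steenrod operations as differential operators} \label{algebra section}

Fix an elementary abelian group $E$ of rank $r \geq 1$. Put
$$ P=\F_p[t_1,\dots,t_r][\Delta^{-1}], \qquad \R=H^*(BE)[\Delta^{-1}].$$
Let $P^{(e)} \subset P$ be the subring of $p^e$th powers, let $\Oo^{(e)}$ be its degree zero part, and let $\Oo=\Oo^{(0)}$. The Steenrod algebra $\A$ acts on $\R$. A module over the semidirect product $\R \rtimes \A$ is an $\R$--module with Steenrod operations satisfying the Cartan formula.

The ring of differential operators on $\R$ is
$$D=\bigcup_e D_e, \qquad D_e=\End_{P^{(e)}}(\R).$$
For an $\A$--module $M$, we write $\R \boxtimes M$ for the evident $D \otimes \A$--module.

\subsection{The structure theorem}

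\begin{thm} \label{structure thm} There is an isomorphism $\R \rtimes \A \cong D \otimes \A$ of graded rings under $\R$, compatible with tensor products of modules over $\R$. If $M$ is a finite dimensional graded $\A$--module, then $\R \otimes M$, with its diagonal Steenrod action, corresponds to a module isomorphic to $\R \boxtimes M$.
\end{thm}

\begin{proof} We identify two formal groupoids. Let $B$ be a supercommutative $\F_p$--algebra with a nilpotent ideal $\mathfrak n$. By an {\em additive map} we mean a polynomial map
$$ f(y,\eta)=\Bigl(y+\sum_{j \geq 1}\xi_jy^{p^j},\ \eta+\sum_{j \geq 0}\tau_jy^{p^j}\Bigr),$$
where $y$ and the $\xi_j \in B$ are even, while $\eta$ and the $\tau_j \in B$ are odd. Call $f$ {\em infinitesimal} if all $\xi_j$ and $\tau_j$ lie in $\mathfrak n$.

A homomorphism $z:\R \ra B$ is an $r$--tuple of pairs $(t_i,x_i)$ in $B$ with $\Delta$ invertible. Infinitesimal maps act on these tuples. By Milnor's description \cite{Mil} of $\A_*$ and its coaction, the arrows of the action groupoid are represented by the completion of $\R \otimes \A_*$ with respect to the degree in $\A_*$. The continuous $\R$--dual, with the convolution product, is $\R \rtimes \A$. Likewise, the groupoid of pairs $(z,z')$ congruent mod $\mathfrak n$ is represented by the system $\R \otimes_{P^{(e)}} \R$, whose dual is $D$. It thus suffices to identify the action groupoid with the product of the groupoid of pairs and the group of infinitesimal maps.

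The Moore matrix $(t_i^{p^j})_{0 \leq j<r}$ is invertible, since its determinant is a product of nonzero linear forms. Let $u_z(y)=y\prod_v(1-y/v)$, where $v$ runs over the nonzero $\F_p$--combinations of the $t_i$. Let $\gamma_z(y)$ be the unique additive polynomial of degree less than $p^r$ with $\gamma_z(t_i)=-x_i$. Then
$$q_z(y,\eta)=(u_z(y),\ \eta+\gamma_z(y))$$
is an additive map vanishing at each $(t_i,x_i)$.

Any additive map vanishing at these pairs is uniquely of the form $g \circ q_z$. Indeed, $u_z$ has an invertible leading coefficient, so an additive polynomial in $y$ can be divided on the right by $u_z$, with remainder of degree less than $p^r$. If the polynomial vanishes at the $t_i$, this remainder is zero. Apply this to the first component, and to the second component minus $\eta+\gamma_z(y)$.

Given $z$ and an infinitesimal $f$, put $z'=fz$, and define $g$ by
\begin{equation} \label{conjugation} q_{z'} \circ f=g \circ q_z. \end{equation}
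By uniqueness, $g$ is infinitesimal, and $(z,f) \mapsto (z,z',g)$ respects composition.

Conversely, let $(z,z',g)$ be given. As a power series, $q_{z'}$ has an additive inverse, so (\ref{conjugation}) has the unique solution
$$f=\mathrm{id}+q_{z'}^{-1}\circ(g \circ q_z-q_{z'}).$$
The expression in parentheses has coefficients in $\mathfrak n$, so $f$ is a polynomial and is infinitesimal. The pairs of $fz-z'$ have entries in $\mathfrak n$ and are zeros of $q_{z'}$, hence are zero. So $fz=z'$, and the groupoids are isomorphic. All of the formulas respect the grading.

Finally, a finite dimensional graded $\A$--module is a representation of the full group of additive power series. So $q_z$ acts on $\R \otimes M$, and (\ref{conjugation}) says that it intertwines the two module structures.
\end{proof}

We write $\A'$ for the copy of $\A$ in $D \otimes \A$.

\subsection{Divided towers and weights}

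The next notion, and the lemma about it, are standard in the theory of stratified bundles \cite{Gi}. A {\em divided tower} is a tower of finitely generated $\Oo^{(e)}$--modules $V_e$, given for large $e$, such that $\Oo^{(e)} \otimes_{\Oo^{(e+1)}} V_{e+1} \ra V_e$ is an isomorphism. A pro-morphism between two of these is {\em linear} if it is represented by $\Oo^{(e')}$--linear maps $V_{e'} \ra V'_e$.

\begin{lem} \label{divided lem} The terms of a divided tower are projective. The kernel and cokernel of a linear pro-morphism of divided towers are divided towers.
\end{lem}

\begin{proof} A Fitting ideal of $V_e$ is generated by $p^k$th powers, for every $k$. If it lies in a maximal ideal, it therefore lies in all powers of that ideal, and is zero. So $V_e$ is projective. Extension of scalars turns a linear pro-morphism into compatible maps $V_e \ra V'_e$. The second statement now follows from the flatness of Frobenius.
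\end{proof}

Let $N$ be a graded $\R \rtimes \A$--module that is finitely generated over $\R$. We use homological degrees. Put
$$N^{(e)}=\Hom_{D_e}(\R,N) \subset N.$$
These form a decreasing sequence of $\A'$--submodules. As $\R$ is free of finite rank over $P^{(e)}$, Morita theory gives
\begin{equation} \label{morita} \R \otimes_{P^{(e)}} N^{(e)} \cong N, \qquad P^{(e)} \otimes_{P^{(e+1)}} N^{(e+1)} \cong N^{(e)}. \end{equation}
The Fitting ideal argument shows that the $N^{(e)}$ are projective, all of the same rank $d$.

The ring $P^{(e)}$ is concentrated in degrees divisible by $|t|p^e$, and has a unit in each such degree. So $N^{(e)}$ occupies at most $d$ residue classes of degrees mod $|t|p^e$. By (\ref{morita}), these sets of classes form an inverse system of surjections. Their limit is a set of at most $d$ elements of
$$\W=\lim_e \Z/|t|p^e \supset \Z,$$
which we call the {\em weights} of $N$. The surjections are eventually bijections, so (\ref{morita}) gives the following.

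\begin{lem} \label{weight lem} For $i \in \Z$, the tower $\{N^{(e)}_i\}_e$ is divided. It is eventually zero if and only if $i$ is not a weight. \qed
\end{lem}

\section{The homology of Tate constructions, and the proof of Theorem \ref{finite thm}} \label{tate section}

For $X \in \B_E$, let $N(X)=\pi_*(\HF \sm X)^{\tau E}$. This is a module over $\R \rtimes \A$. Since $\HF \sm X$ is a finite extension of suspensions of $\HF$ with trivial action, $N(X)$ is finitely generated over $\R$, and hence projective. For the same reason, $X \mapsto (\HF \sm X)^{\tau E}$ is a symmetric monoidal functor to modules over $\HF^{\tau E}$. So $N$ takes smash products to tensor products, and duals to duals. In particular,
\begin{equation} \label{dual weights} \text{the weights of $N(DX)$ are the negatives of those of $N(X)$.} \end{equation}

\begin{prop} \label{homology prop} Let $N=N(X)$, and choose $c \in \Z$ so that no integer less than $c$ is a weight. Let $T_m=\tau_{\geq c}X_m^{\tau E}$.

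{\bf (a)} The tower $\{\pi_iX_m^{\tau E}\}_m$ is pro-zero for $i<c$.

{\bf (b)} For each $i$, the natural map $\{H_i(T_m)\}_m \ra N_i$ is a pro-monomorphism. It has the same image as a pro-monomorphism $\{N_i^{(e)}\}_e \ra N_i$ given by a $P$--linear endomorphism $\sigma$ of $N$. If $X=S$, then $\sigma=1$.
\end{prop}

\begin{proof} Let $F$ be the $n$--skeleton of a minimal cell structure on $\HF$, so that $M=H^*(F)=\A/\A^{>n}$. We compute the pro-groups $\{\pi_*(F \sm X_m^{\tau E})\}_m$.

Take a minimal Adams tower $F=F_0 \leftarrow F_1 \leftarrow \cdots$, with associated free resolution $L_* \ra M$. Then $L_0=\A$, and for $s \geq 1$ the generators of $L_s$ have degree at least $n+s$. The pro-spectra
$$\{F \sm S_m/p^a\}_{m,a} \quad \text{and} \quad \{\tau_{\leq m}(F/F_s)\}_{m,s}$$
are equivalent, since both are the pro-$p$ completion of $F$. Apply the exact functor $(- \sm X)^{\tau E}$. By Lemma \ref{standard lem}, $\pi_*X_m^{\tau E}$ has bounded exponent, so the first system yields the pro-groups we want. The second yields a spectral sequence of pro-groups, with
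$$E_1^s=\underline{\Hom}_{\A}(L_s,N)=\underline{\Hom}_{\R \rtimes \A}(\R \otimes L_s,N).$$
Here $\underline{\Hom}(L,N)$ means the pro-group $\{\Hom(L_k,N)\}_k$, when $L$ is a filtered colimit of finitely presented modules $L_k$. The filtration is finite at each Adams stage, and the abutment is the formal inverse limit of these stages. So there is no further question of convergence.

A short exact sequence of flat modules is a filtered colimit of split sequences of finitely presented modules, so $\underline{\Hom}(-,N)$ is exact on it. Hence $E_2$ can be computed from any flat resolution of $\R \otimes M$. Now $\R=\colim_e D \otimes_{D_e}\R$ is a colimit of finitely generated projective $D$--modules. By Theorem \ref{structure thm}, $\R \boxtimes L_*$ is therefore such a resolution.

In stem $i$, $\underline{\Hom}(\R \boxtimes L_s,N)$ is the formal product of the towers $\{N^{(e)}_{i+s-k}\}_e$, with one factor for each generator of $L_s$, where $k$ is its degree. If $s \geq 1$ and $i<c+n$, each factor is pro-zero, by Lemma \ref{weight lem}. We conclude that
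\begin{equation} \label{edge} \{\pi_i(F \sm X_m^{\tau E})\}_m \cong \{N_i^{(e)}\}_e \quad \text{for } i<c+n. \end{equation}

Taking $n=0$ proves (a). By (a), we may replace $X_m^{\tau E}$ by $T_m$ in (\ref{edge}), and $\pi_i(F \sm T_m)=H_i(T_m)$ in this range. The natural map to $N_i$ is the edge homomorphism, followed by evaluation on the generator $1 \otimes 1$ of $\R \otimes M$. It is thus a pro-monomorphism. In $\R \boxtimes M$, this generator is $\sigma(1 \boxtimes 1)$ for some $\sigma \in 1+\R \otimes \A'^{>0}$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite thm}] Here $r=1$ and $\Oo=\F_p$, and all the groups in the proposition are finite. By Lemma \ref{standard lem}(d) and Proposition \ref{homology prop}(a), $X^{tC_p}$ is $p$--complete and bounded below. Passing to the limit in (\ref{edge}) gives
$$H_i(X^{tC_p}) \cong \bigcap_e N^{(e)}_i.$$
There are finitely many weights, so $X^{tC_p}$ is finite. It is zero exactly when no weight is an integer. By (\ref{dual weights}), if $X^{tC_p}=0$ then $(DX)^{tC_p}=0$.

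In general, let $Y=X^{tC_p}$, with trivial action. The identity of $Y$ is an element of $\pi_0(DY \sm X)^{tC_p}$. It is represented by an equivariant map $g:Y \ra S^{kV} \sm X$ for some $k$. Smashing with $S^{\pm kV}$ does not change Tate constructions, and $Y \simeq Y^{tC_p}$ by the Segal conjecture. So the cofiber of $g$ has trivial Tate construction, and hence so does its dual. The pairing for $X$ is thereby identified with the pairing for $Y$, which is perfect.
\end{proof}

In Example \ref{exotic}, the only weight is $-2\lambda$, as an element of the pro-$p$ part of $\W$. This is an integer only if $\lambda$ is, which explains the vanishing claimed there.

\begin{cor} \label{split cor} Let $\Psi$ be the iterated Tate construction along a flag of normal subgroups of $G$ ending at $H$. Then $\Psi:\B_G \ra \B_{G/H}$ commutes with duals. For $X \in \B_G$ and any Borel $G$--spectrum $W$, the map $\Psi X \sm \Psi W \ra \Psi(X \sm W)$ has a $G/H$--equivariant left inverse.
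\end{cor}

\begin{proof} The first statement follows by iterating the theorem. The left inverse is the adjoint of the evaluation map $\Psi DX \sm \Psi(X \sm W) \ra \Psi W$.
\end{proof}

\section{Continuation along a central subgroup} \label{continuation section}

In this section, $E$ is a nontrivial central elementary abelian subgroup of $G$, and $Q=G/E$. Choose a model for $EQ$ with finite skeleta. For a Borel $Q$--spectrum $W$, put
$$W^{[j]}=F(EQ^{(j)}_+,W)^{hQ}.$$
This is a finite limit of copies of $W$.

If $h \in H^*(BE)$ has even degree, its Evens norm restricts to $h^{|Q|}$. So, by Lemma \ref{standard lem}(a),
\begin{equation} \label{lifting} \text{some $p^e$th power of $h$ is the image of an element of $\pi_*S_m^{hG}$.} \end{equation}
In particular, we may take $\delta \in \pi_*S_m^{hG}$.

\begin{lem} \label{krull lem} Let $X \in \B_G$, and fix $m$. If $f \in \pi_0X_m^{hG}$ maps to zero in $\pi_0(X_m^{\tau E})^{[j]}$ for all $j$, then $f$ vanishes near every generic point of $E$.
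\end{lem}

\begin{proof} Let $M=\pi_*X_m^{hG}$, and let $M_j$ be the kernel of $M \ra \pi_*(X_m^{hE})^{[j]}$. This is the filtration of the spectral sequence
$$H^*(Q;\pi_*X_m^{hE}) \Rightarrow M.$$
It is finite in each degree, as $X_m$ is bounded above.

Choose $u_1,\dots,u_r \in \pi_{2*}S_m^{hG}$ lifting powers of the $t_i$. Choose $\zeta_1,\dots,\zeta_s \in \pi_{2*}S_m^{hQ}$ lifting powers of a homogeneous system of parameters for $H^*(BQ)$. By Evens' theorem \cite{Ev}, $E_2$ is finitely generated over $\Z_p[u_1,\dots,u_r,\zeta_1,\dots,\zeta_s]$, and therefore so is $E_\infty$. The $u_i$ have filtration zero. Thus, if $\mathfrak q=(\zeta_1,\dots,\zeta_s)$, each $\mathfrak q^kM$ contains some $M_j$.

By hypothesis $f \in M_j[\delta^{-1}]$ for all $j$. At a generic point of $E$, $\mathfrak q$ vanishes and $\delta$ does not. Localize there, and apply Krull's intersection theorem.
\end{proof}

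The ring $A_m=\pi_0(S_m^{\tau E})^{hQ}$ acts on $X_m^{\tau E}$ by $Q$--maps, and it maps to $\R_0$. An element of an $A_m$--module will be called {\em torsion} if it is killed by an element of $A_m$ whose image in $\R_0$ is not nilpotent.

\begin{prop} \label{continuation prop} {\bf (a)} Let $X \in \B_G$ and $x \in \lim_m \pi_0(X_m^{\tau E})^{[j]}$. If every component of $x$ is torsion, then $x=0$.

{\bf (b)} Let $Y \in \B_Q$. If $g \in \pi_0Y^{hQ}$ maps to zero in $\pi_0(Y \sm S_m^{\tau E})^{[j]}$ for all $m$ and $j$, then $g=0$.
\end{prop}

\begin{proof} By (\ref{lifting}), the image of $A_m$ in $\R_0$ contains $\Oo^{(e)}$ for large $e$. By Proposition \ref{homology prop}(b) for $X=S$, it is contained in any given $\Oo^{(e)}$ for large $m$. So divided towers are objects of the abelian category of pro-modules over $\{A_m\}$, and morphisms between them there are linear. In this category, Proposition \ref{homology prop}(b) and Lemma \ref{weight lem} say that $\{H_i(T_m)\}_m$ is isomorphic to a divided tower.

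Let $F=\tau_{\leq n}(S/p^a)$. For a Borel $Q$--spectrum $T$, the spectrum $(F \sm T)^{[j]}$ has a finite filtration, natural in $T$, whose layers are suspensions of $\HF \sm T$. Take $T=T_m$, and regard the resulting spectral sequences as one spectral sequence of pro-modules. Its first page consists of divided towers. By Lemma \ref{divided lem}, so does every page. Thus $\{\pi_0(F \sm T_m)^{[j]}\}_m$ has a finite filtration with divided quotients.

The terms of a divided tower are projective over a domain. So a compatible family of torsion elements in a divided tower is zero. By induction along the filtration, the same is true in $\{\pi_0(F \sm T_m)^{[j]}\}_m$.

By Proposition \ref{homology prop}(a), we may regard $x$ as a compatible family of torsion elements of the groups $\pi_0T_m^{[j]}$. We have just seen that it dies in $\pi_0(F \sm T_m)^{[j]}$ for all $m$, $n$ and $a$. For fixed $m$, the map to this group is injective when $n$ and $a$ are large, since $T_m$ is bounded below and $\pi_*T_m$ has bounded exponent. This proves (a).

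For (b), use the same spectral sequence with $T_m=Y \sm \tau_{\geq 0}S_m^{\tau E}$, and compare it with the one for $T=Y$. We have $\{H_*(T_m)\}_m \cong H_*(Y) \otimes \{\Oo^{(e)}\}_e$. As the differentials are linear, each page for $\{T_m\}$ is obtained from the page for $Y$ by tensoring over $\F_p$ with $\{\Oo^{(e)}\}_e$. Hence $\pi_0(F \sm Y)^{[j]}$ injects into $\lim_m \pi_0(F \sm T_m)^{[j]}$. So $g$ dies in all of the finite groups $\pi_0(F \sm Y)^{[j]}$, and their inverse limit is $\pi_0Y^{hQ}$.
\end{proof}

\section{The proofs of Theorems \ref{nil thm} and \ref{flag thm}} \label{nil section}

\subsection{Nilpotence}

\begin{prop} \label{vanishing prop} Let $X \in \B_G$ and $f \in \pi_0X^{hG}$. Suppose that $f$ maps to zero in $\pi_0(X^{tZ})^{hC_G(Z)/Z}$ for every $Z \leq G$ of order $p$. Then every $f_m$ vanishes near every point of $G$.
\end{prop}

\begin{proof} The hypothesis passes to subgroups, and we use induction on $|G|$. Let $\alpha$ be a generic point of $E \leq G$.

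Suppose first that $E$ is central, and choose $Z \leq E$ of order $p$. By Lemma \ref{krull lem} applied to $Z$, each $f_m$ is killed by an element $u$ whose restriction to $Z$, and hence to $E$, is not nilpotent. A power of $u$ divided by a power of $\delta$ has degree zero. So the image of $f$ in $\pi_0(X_m^{\tau E})^{[j]}$ is torsion for all $m$ and $j$. By Proposition \ref{continuation prop}(a), it is zero. Now Lemma \ref{krull lem}, applied to $E$, shows that $f_m$ vanishes near $\alpha$.

Otherwise $C=C_G(E)$ is a proper subgroup. Transfers from proper subgroups of $E$ vanish in $H^*(BE)$. So, for $v \in H^*(BC)$, the double coset formula gives
\begin{equation} \label{transfer} (\mathrm{tr}_C^Gv)(\alpha)=\sum_{gC \in (G/C)^E} v(g^{-1}\alpha). \end{equation}
By Quillen's theorem, $g^{-1}\alpha$ and $\alpha$ are the same point of $C$ only when $g \in C$. Distinct ring homomorphisms to a field are linearly independent. So the sum is nonzero for some homogeneous $v$ of positive degree, and then also for all $v^{p^e}$.

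By induction, some $v^{p^e}$ has a lift $u \in \pi_*S_m^{hC}$ that kills the restriction of $f_m$ to $C$. Then $\mathrm{tr}(u)f_m=\mathrm{tr}(u \cdot \mathrm{res}f_m)=0$, while $\mathrm{tr}(u)(\alpha) \neq 0$ by (\ref{transfer}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{nil thm}] The condition is necessary, by Corollary \ref{split cor} and the K\"unneth theorem. We prove that it is sufficient by induction on $|G|$, starting from the nonequivariant theorem.

For each $Z$ of order $p$, the map $S \ra X^{tZ}$ satisfies the condition in $\B_{C_G(Z)/Z}$, and so is smash nilpotent. The Tate construction is lax monoidal. After replacing $f$ by a smash power, we may therefore assume that $f$ satisfies the hypothesis of Proposition \ref{vanishing prop}, and also that $f$ is nonequivariantly null.

Fix a homogeneous system of parameters for $H^*(BG)$, with $d$ elements. For each $m$, the proposition gives lifts $u_1,\dots,u_d \in \pi_*S_m^{hG}$ of powers of these parameters, all of which kill $f_m$. Let $K$ be the smash product over $S_m$ of the fibers of the maps $u_i$. Then $(f^d)_m$ factors through $K \sm X^{\sm d}$.

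The complex $K \sm_{S_m} \HF$ has finite dimensional hypercohomology. As $G$ is a $p$--group, it is perfect over $\F_p[G]$. The object $K \sm X^{\sm d}/p$ is a finite extension of suspensions of it, so $(K \sm X^{\sm d})^{tG}=0$.

Since $d$ does not depend on $m$, Lemma \ref{standard lem}(d) shows that $f^d$ is zero in $\pi_0(X^{\sm d})^{tG}$. Thus $f^d$ factors through $EG^{(k)}_+ \sm X^{\sm d}$ for some $k$. Finally, $f \sm G_+=0$, so a power of $f$ vanishes on $EG^{(k)}_+$. Hence $f$ is smash nilpotent.
\end{proof}

\subsection{Changing the flag}

\begin{prop} \label{exchange prop} Let $E \cong C_p \times C_p$ be central in $G$, let $Z<E$ have order $p$, and let $\Psi W=(W^{tZ})^{tE/Z}$. For $X \in \B_G$ and $f \in \pi_0X^{hG}$, the following are equivalent.

{\bf (i)} $f$ maps to zero in $\pi_0(X_m^{\tau E})^{[j]}$ for all $m$ and $j$.

{\bf (ii)} $f$ maps to zero in $\pi_0(\Psi X_m)^{[j]}$ for all $m$ and $j$.

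{\bf (iii)} $\Psi f=0$ in $\B_{G/E}$.

\noindent In particular, {\em (iii)} does not depend on $Z$.
\end{prop}

\begin{proof} Put $Q=G/E$. Clearly (iii) implies (ii). The natural map $W^{\tau E} \ra \Psi W$ shows that (i) implies (ii).

Assume (ii), and fix $m$ and $j$. Let $U$ be the representation of $G/Z$ induced from a nontrivial character of the central subgroup $E/Z$, so that $U^{E/Z}=0$. Then $\Psi W=\colim_k(S^{kU} \sm W^{tZ})^{hE/Z}$. Put
$$X'=S^{kU} \sm D(EQ^{(j)}_+) \sm X,$$
and let $f'$ be the image of $f$ under $X \ra X'$. For large $k$, $f'_m$ is zero in $\pi_0((X'_m)^{tZ})^{hG/Z}$. By Lemma \ref{krull lem} applied to $Z$, $f'_m$ is killed by an element that is not nilpotent on $E$. Smashing with $S^{kU}$ does not change $(-)^{\tau E}$, so the image of $f$ in $\pi_0(X_m^{\tau E})^{[j]}$ is torsion. This holds for all $m$, and Proposition \ref{continuation prop}(a) gives (i).

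It remains to deduce (iii) from (ii). Let $Y=\Psi X$ and $g=\Psi f$. By Corollary \ref{split cor}, $g$ maps to zero in $\pi_0(Y \sm \Psi S_m)^{[j]}$. This is condition (ii) for the inflation of $g$ to $G$. So that inflation satisfies (i), and $g=0$ by Proposition \ref{continuation prop}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{flag thm}] We may assume that $H=G$. We show by induction on $|G|$ that, for every ring $R$ in $\B_G$, the type of $\Psi_\phi R$ does not depend on $\phi$.

If two flags begin with the same subgroup $Z$, apply the inductive hypothesis to $R^{tZ}$. If they begin with $Z \neq Z'$, we may therefore assume that both continue with $E=ZZ'$, and agree from there on. Let $\Psi,\Psi':\B_G \ra \B_{G/E}$ be the two double Tate constructions.

Let $I \ra S$ be the fiber of the unit of $\Psi'R$. Inflate it to $G$, and view the composite $I \ra S \ra R$ as an element of $\pi_0(DI \sm R)^{hG}$. This element is killed by $\Psi'$, and so by $\Psi$. Thus the unit of $\Psi R$ factors through $\Psi'R$ in $\B_{G/E}$. This factorization persists under the remaining Tate constructions. If the ring for the second flag is $K(n)$--acyclic, so is the ring for the first. By symmetry, the types agree.
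\end{proof}

\section{The Balmer spectrum, and the proof of Theorem \ref{main thm}} \label{thick section}

For $X$ in $\B_G$ or $\C_G$, let $\supp X$ be the set of pairs $(H,n)$, with $H$ taken up to conjugacy, such that $\type_X(H) \leq n<\infty$.

Let $\phi$ be a flag for $H$. Each $\Psi_\phi(X \sm X')$ is a module over $\Psi_\phi \End(X)$. So $(H,n) \notin \supp X$ if and only if $\Psi_\phi(X \sm X')$ is $K(n)$--acyclic for all $X' \in \B_G$. The objects $X$ with this property form a thick tensor ideal. With Corollary \ref{split cor}, we also get
$$\supp(X \sm X')=\supp X \cap \supp X'.$$

\begin{proof}[Proof of Theorem \ref{main thm}(a)] We have just seen that the condition is necessary. Conversely, assume it, and consider
$$f=D\xi_X \sm \eta: S \ra DI_X \sm \End(X'),$$
where $\eta$ is the unit. Fix a flag $\phi$ and $n \leq \infty$.

If $\Psi_\phi \End(X)$ is $K(n)$--acyclic, then so is $\Psi_\phi \End(X')$, and $K(n)_*(\Psi_\phi \eta)=0$. Otherwise the unit of $\Psi_\phi \End(X)$ is injective in $K(n)_*$. As $\Psi_\phi$ is exact and commutes with duals, we then have $K(n)_*(\Psi_\phi D\xi_X)=0$.

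In both cases $K(n)_*(\Psi_\phi f)=0$. By Theorem \ref{nil thm}, $\xi_X \sm X'$ is smash nilpotent, so $X' \in \langle X \rangle$.
\end{proof}

For pairs $x$ and $y$, write $x \leadsto y$ if every object of $\C_G$ whose support contains $x$ has $y$ in its support. This is a partial order. By \cite[Corollary 10.6]{BS}, in the form given in \cite[\S 4]{KL}, a set $\{(H,n) : f(H) \leq n<\infty\}$ is the support of an object of $\C_G$ exactly when it is closed under $\leadsto$.

The idea that such relations should lift along a fully faithful functor is taken from Sanders \cite{San}. We give a direct argument.

\begin{proof}[Proof of Theorem \ref{main thm}(b)] Let $y \notin \supp X$, and put $U=\{z : z \leadsto y\}$. We must show that $U$ does not meet $\supp X$.

Finite spectra with trivial action show that heights in $U$ are at most the height of $y$, so $U$ is finite. Taking wedges of smash products, we see that every subset of $U$ closed under $\leadsto$ in $U$ has the form $U \cap \supp Y$ with $Y \in \C_G$. There is also $W \in \C_G$ whose support is the complement of $U$. For this, take the least $n$ with $(H,n) \notin U$, choose an object supported at $(H,n)$ but not at $y$, and form the wedge over all $H$.

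Suppose that $U$ meets $\supp X$. Choose $x$ in the intersection so that
$$A=\{z \in U : x \leadsto z\}$$
meets $\supp X$ only in $x$. Choose $M,Y \in \C_G$ whose supports meet $U$ in $A$ and $A \setminus \{x\}$ respectively. Note that $y \in \supp Y$. We omit $b$ from the notation. By part (a),
$$X \sm Y \in \langle W \rangle \quad \text{and} \quad M \in \langle X \vee Y \vee W \rangle.$$

By the second relation and \S\ref{xi subsection}, $\xi_X^k \sm \xi_W^k \sm \xi_Y^k \sm M=0$ for some $k$. So $\xi_W^k \sm \xi_Y^k \sm M$ factors through an object of $\langle X \rangle$. The cofiber $C$ of $\xi_Y^{k+1} \sm M$ lies in $\langle Y \rangle$. By the first relation, any map from an object of $\langle X \rangle$ to $C$ is killed by a power of $\xi_W$. Hence, for large $j$, the composite
$$I_W^j \sm I_Y^k \sm M \ra M \ra C$$
is null in $\B_G$.

This composite is defined in $\C_G$, and $b$ is faithful. So there is a map $g:I_W^j \sm I_Y^k \sm M \ra I_Y^{k+1} \sm M$ in $\C_G$ that commutes with the maps to $M$. Put
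$$w=\xi_W^j \sm 1-(\xi_Y \sm 1)\circ g:\ I_W^j \sm I_Y^k \sm M \ra I_Y^k \sm M.$$
Then $(\xi_Y^k \sm M) \circ w=0$.

For $z=(H,n)$, let $h_z=K(n)_*\Phi^H$, a homology theory on $\C_G$. The map $h_y(\xi_W)$ is an isomorphism and $h_y(\xi_Y)=0$, so $h_y(w)$ is an isomorphism. Applying the relation $x \leadsto y$ to the cofiber of $w$, we see that $h_x(w)$ is an isomorphism. So is $h_x(\xi_Y)$, since $x \notin \supp Y$. Therefore $h_x(M)=0$, contrary to the choice of $M$.
\end{proof}

In both $\C_G$ and $\B_G$, the principal thick tensor ideals are now classified by the same supports. The last assertion of the theorem follows.

\begin{proof}[Proof of Corollary \ref{smith cor}] Part (a) holds for objects of $\C_G$, by \cite{six} and \cite[\S 5]{KL}. So it follows from Theorem \ref{main thm}(b).

For (b), we use the argument of Kuhn and Lloyd. Suppose that $k_{n+r}(X)<k_n(\Psi_\phi X)$. Using Jeff Smith's idempotents, they show in \cite[\S 6]{KL} that there is then an idempotent $\epsilon \in \Z_{(p)}[\Sigma_k]$, for some $k$, such that $\epsilon X^{\sm k}$ is $K(n+r)$--acyclic while $\epsilon(\Psi_\phi X)^{\sm k}$ is not $K(n)$--acyclic. The map $(\Psi_\phi X)^{\sm k} \ra \Psi_\phi(X^{\sm k})$ is $\Sigma_k$--equivariant, and it is injective in $K(n)_*$ by Corollary \ref{split cor}. So $F=\epsilon X^{\sm k}$ has $\type_F(G) \leq n$ and $\type_F(\{e\})>n+r$, contradicting (a). The case $n=\infty$ follows by taking $n$ large.
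\end{proof}

\section{Spherical fibrations, and the proof of Theorem \ref{pic thm}} \label{pic section}

Let $\Pic_0(G)$ be the group of invertible objects of $\B_G$ with underlying spectrum $S$. Since the reduced homology of $BG$ is $p$--primary,
$$\Pic_0(G)=[BG,BGL_1S]=[BG,BF],$$
and this is a pro-$p$ abelian group. Call an invertible object {\em linear} if it is $bS^V$ for some $V \in RO(G)$. We will use the fact that an additive map from a $\Z_p$--module to $\Z_p$ or to $\W$ lands in the pro-$p$ part and is $\Z_p$--linear.

\subsection{Elementary abelian groups}

Let $E$ be elementary abelian. For each maximal subgroup, choose an irreducible real representation $\chi$ with that kernel. It has dimension $|t|$, and its Euler class is a linear form $\ell_\chi$.

\begin{lem} \label{elab lem} The $\Z_p$--module $\Pic_0(E)$ is generated by the $S^{\chi-|t|}$.
\end{lem}

\begin{proof} Let $L \in \Pic_0(E)$, with Thom class $u$, so that $N=N(L)=\R u$. As $\Oo$ is a unique factorization domain, $N^{(e)}$ is free on an element $g_eu$, where $g_e$ is a homogeneous unit of $\R$. By (\ref{morita}), $g_{e+1}/g_e$ is a unit of $P^{(e)}$. So, up to scalars,
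$$g_e=g\prod_\chi \ell_\chi^{a_{\chi,e}},$$
where $g$ is independent of $e$ and congruent to $1$ mod $(x_1,\dots,x_r)$, and each sequence $a_{\chi,e}$ converges in $\Z_p$.

The limits are additive in $L$. For the objects $S^{\chi-|t|}$ they form the standard basis. So we may assume that all the limits are zero. Then $gu$ lies in every $N^{(e)}$. It is killed by $\A'^{>0}$, as the only weight is $0$. Hence $gu$ is killed by all Steenrod operations of positive degree.

We claim that $g=1$. If not, $p$ is odd. Let $h$ be the nonzero term of $g-1$ of lowest exterior degree $k$. As $g$ has degree zero, $k \geq 2$, and $h$ has a pole along some linear form. Say the pole is along $t_1$, and has order $n$.

The Milnor operations are $Q_j=\sum_i t_i^{p^j}\partial/\partial x_i$. Since $Q_ju \in H^*(BE)u$, we have $g^{-1}Q_jg \in H^*(BE)$, and so $Q_jh \in H^*(BE)$. Thus the nonzero reduction of $t_1^nh$ mod $t_1$ is killed by all the $Q_j$. By the invertibility of the Moore matrix of $t_2,\dots,t_r$, it is killed by $\partial/\partial x_i$ for all $i \geq 2$. This contradicts $k \geq 2$.

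So $\pi_*(\HF \sm L)^{hE} \cong H^{-*}(BE)$ as $\A$--modules. The spectral sequence for $L^{hE}$ given by an Adams tower of $S$ thus has $E_2=\operatorname{Ext}^{s,t}_{\A}(\F_p,H^*(BE))$. By \cite[Theorem 1.1]{AGM}, this is a finite sum of groups $\operatorname{Ext}^{s-k,t-k}_{\A}(H^*(BE'),\F_p)$ with $E'$ elementary abelian, so it vanishes for $t<s$. Hence $u$ is a permanent cycle. By compactness, it lifts to $\pi_0L^{hE}$, and the lift is an equivalence $S \ra L$.
\end{proof}

For invertible $L \in \B_E$ and $H \leq E$, let $w_H(L) \in \W$ be the unique weight of $N(L|_H)$. For trivial $H$, we mean the dimension of $L$. This is additive in $L$, and $w_H(bS^V)=\dim V^H$. By the lemma, Borel's formula holds for every $L$:
\begin{equation} \label{borel} p\,w_E=\sum_{H<H'<E} w_{H'}-w_H \quad \text{if } E/H \cong C_p \times C_p. \end{equation}
If the exponent of $S^{\chi-|t|}$ in $L$ is $\lambda_\chi$, then $w_{\ker\chi}-w_E=|t|\lambda_\chi$. So $L$ is linear if and only if all the $w_H(L)$ are integers.

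\subsection{General $p$--groups}

\begin{lem} \label{linear lem} Let $L \in \B_G$ be invertible. If $\beta L \sm \beta L^{-1} \ra \beta S$ is a $p$--adic equivalence, then $L$ is linear. Moreover, $bS^V \simeq S$ if $\dim V^H=0$ for all $H$.
\end{lem}

\begin{proof} By the Segal conjecture, $Y=\beta L$ is invertible among $p$--complete genuine $G$--spectra. So each $\Phi^HY$ is $p$--adically a sphere, say of dimension $d(H)$. We check that $d$ satisfies the Borel--Smith conditions. Let $H \lhd K$, and let $Y_1$ be the completion of the genuine $K/H$--spectrum $\Phi^HY$. As $Y_1$ is invertible, $Y_1 \sm \beta\HF \simeq \beta(Y_1 \sm \HF)$.

If $K/H$ is elementary abelian, taking geometric fixed points gives $w_{K/H}(Y_1)=d(K)$. So $d$ satisfies Borel's formula, by (\ref{borel}).

Suppose instead that $K/H$ has a unique subgroup $H'/H$ of order $p$. After smashing with $\widetilde E(K/H)$, $Y_1$ agrees with the inflation of $\Phi^{H'/H}Y_1$. Smash also with $\beta\HF$, and use the Thom isomorphism. We find that $\widehat H^*(K/H;\F_p)$ has a unit in degree $d(H)-d(H')$. So this number is even if $K/H$ is cyclic of order greater than $2$, and is divisible by $4$ if $K/H$ is quaternion.

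These conditions characterize the dimension functions of virtual real representations of a $p$--group \cite{DH}, \cite[III.5]{tD}. So we may assume that $d=0$, and both statements reduce to showing that then $L \simeq S$.

Now $Y$ and $Y'=\beta L^{-1}$ are connective. So $\pi_0^G(Y \sm Y')$ is generated by transfers of products of elements of $\pi_0^HY$ and $\pi_0^HY'$. Some element has underlying degree prime to $p$, and transfers from proper subgroups do not. Hence some element of $\pi_0^GY=\pi_0L^{hG}$ has degree prime to $p$.
\end{proof}

Let $G$ be nontrivial, with Frattini subgroup $G^*$, and let $E=G/G^*$. Suppose that $L$ is invertible, and linear on every proper subgroup. By the Segal conjecture, the completion $L'$ of $L^{\tau G^*}$ is an invertible object of $\B_E$ that is linear on proper subgroups, and $L \mapsto L'$ preserves smash products. Put $w(L)=w_E(L')$. The proof of the next lemma is a version of Carlsson's reduction \cite{Car}.

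\begin{lem} \label{carlsson lem} If $w(L)$ is an integer, then $L$ is linear. This is always the case if $G$ is not cyclic.
\end{lem}

\begin{proof} If $G$ is not cyclic, then (\ref{borel}) shows that $p\,w(L)$ is an integer, and hence so is $w(L)$. If $w(L)$ is an integer, then $L'$ is linear.

Let $Y=\beta L$. By Lemma \ref{linear lem}, it suffices to show that the map of genuine $E$--spectra $\Phi^{G^*}Y \ra \beta L'$ is a $p$--adic equivalence. For the same will then be true of $L^{-1}$, and the pairing in that lemma will be a $p$--adic equivalence on all geometric fixed points.

On proper subgroups of $E$, the map is a $p$--adic equivalence by the Segal conjecture. Let $V$ be the reduced complex regular representation of $E$. The functor $F(S^{\infty V},-)$ kills cofree spectra, and does not change spectra that are trivial on proper subgroups. So it suffices to show that $F(S^{\infty V},\Phi^{G^*}Y)^E$ is $p$--adically trivial.

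We know that $F(S^{\infty V},Y)^G=0$. Filter $Y$ by isotropy. The fiber of the map between these two spectra is a finite extension of the spectra
$$\lim_k\,(S^{-kV^H} \sm \Phi^HY)_{hN_G(H)/H}, \qquad H \not\geq G^*.$$
Such an $H$ is proper, so $\Phi^HY$ is $p$--adically a sphere.

If $K/H$ is an elementary abelian subgroup of $N_G(H)/H$, then $K \neq G$, and so $V^K \neq 0$. By Quillen's theorem, the Euler class of $V^H$ is therefore nilpotent. So the colimit of the cohomology groups of the tower is zero. For a tower of bounded below spectra of finite type, this implies that the limit is $p$--adically trivial, by the inverse limit of Adams spectral sequences \cite{CMP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pic thm}] Let $L \in \Pic_0(G)$. We first multiply $L$ by elements of the image of $J$ so as to make it linear on all cyclic subgroups. We treat their conjugacy classes in order of increasing size.

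Let $C \neq \{e\}$ represent the next class. By Artin's induction theorem, there is $V \in RO(G)$ such that $\dim V^C \neq 0$, while $\dim V^{C'}=0$ for every cyclic $C'$ not conjugate to $C$. By Lemma \ref{linear lem}, for $\mu \in \Z_p$ the object $J(\mu V)$ is trivial on the subgroups already treated. On $C$, the elements $w(J(\mu V))$ form an open subgroup of $\W$. As $\Z$ is dense in $\W$, some $\mu$ makes $w(L \sm J(\mu V))$ an integer. By Lemma \ref{carlsson lem}, $L \sm J(\mu V)$ is then linear on $C$.

Once $L$ is linear on all cyclic subgroups, the same lemma shows inductively that it is linear on all subgroups. So $J$ is onto.

By Lemma \ref{linear lem}, $J$ kills every $V$ whose dimension function is zero. If the dimension function is not zero, Artin's theorem gives a minimal cyclic $C$ with $\dim V^C \neq 0$. Then $V|_C$ is a $\Z_p$--combination of virtual representations whose dimension functions vanish on proper subgroups. So $w(J(V)|_C)$ is defined, and its image in $\Z_p$ is $\dim V^C$. Thus $J(V) \neq 0$. The rank is given by Artin's theorem once more.
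\end{proof}

\section{Final remarks}

The restriction to $p$--groups costs little. Let $\Gamma$ be any finite group, with Sylow $p$--subgroup $G$. By the transfer, each $X \in \B_\Gamma$ is a retract of $\Gamma/G_+ \sm X$. Choose $Y \in \C_G$ with $\langle X|_G \rangle=\langle bY \rangle$. The projection formula then shows that $X$ and $b(\Gamma_+ \sm_G Y)$ generate the same thick tensor ideal of $\B_\Gamma$.

Our results describe the ideals and the invertible objects of $\B_G$, but not all of its objects. A homotopy action of an elementary abelian group determines the stratified bundles $\{N^{(e)}_i\}_e$ on the complement of the rational hyperplanes in projective space. We do not know which bundles occur.

\end{document}
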